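# Dimers on Riemann surfaces: height fluctuations from the invariance principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berestycki, Laslier and Ray proved that Temperleyan dimer heights on a Riemann surface have a universal scaling limit, assuming an invariance principle and regularity of the graph down to the lattice scale. We show that the invariance principle alone makes the instanton component, and all height correlations at distinct points, converge to those of an explicit compactified Gaussian free field. This holds on every compact surface, with finitely many monomers of either colour. Convergence in law in negative Sobolev spaces follows from a crossing estimate above a mesoscopic scale, and we find the optimal exponent for that scale.

## 1. Introduction

### 1.1 Background and main result

Superposing a weighted graph on a surface $M$ with its dual gives a bipartite graph, called **Temperleyan**. After some vertices, the **monomers**, are removed, one can sample a perfect matching with probability proportional to the product of its weights. The associated height function is multivalued. It splits into a single-valued **scalar component** and a finite-dimensional **instanton component**.

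Berestycki, Laslier and Ray [BLR1, BLR2] showed that the centred height, integrated against a test function, has a universal and conformally invariant limit. They remove exactly $-\chi(M)$ white vertices. Besides convergence of random walk to Brownian motion, they assume a crossing estimate down to the lattice spacing $\delta$, bounded density of vertices, and bounded winding of edges. We determine how much of this microscopic information is needed.

**Theorem 1.1.** *Let $M$ be any compact Riemann surface, with or without boundary. Let $G^\delta$ be Temperleyan discretisations of $M$ which have a dimer cover, with finitely many black and white monomers converging to distinct interior points. Suppose that the random walk, which need not be reversible, converges to Brownian motion up to time change.*

*(a) With no further assumption, the law of the instanton component and all height correlations at distinct points converge to those of a compactified Gaussian free field. The limit depends only on the conformal type of $M$ with its coloured marked points.*

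*(b) Suppose also that a crossing estimate holds above some scale $\rho\to0$, and that points at distance $\rho$ are separated by $O(\rho^{-2\beta})$ edges, where $0\le\beta<1$. Then the centred height converges in law to this field in $H^{-a}_{\rm loc}$ for every $a>\beta$.*

*(c) Convergence in law can fail for every $\beta\ge1$.*

The precise statements are Theorems 5.1 and 6.1 and Proposition A.1. The setting of [BLR1] is the case $\rho\asymp\delta$, $\beta=0$. On graphs where points at distance $r\ge\delta$ are separated by $O(r/\delta)$ edges, the crossing estimate is needed only above the scale $\delta^{1/3+\varepsilon}$, and the exponent $1/3$ is optimal.

### 1.2 Relation with previous work

Conformal invariance of Temperleyan heights goes back to Kenyon [Ke]. Universality in simply connected domains is due to [BLR0]. Ray and Yu [RY] extended it to some planar random environments using quantitative crossing estimates. On the torus, Dubédat [Du] obtained the compactified free field for isoradial graphs, and Dubédat and Gheissari [DG] treated the instanton component on more general graphs.

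The closest work on general surfaces is that of Basok [Ba1], who obtains the compactified free field for regular t-embeddings, given tightness or generic punctures. His identification of the limit in [BLR1] is conditional on extending that paper to conical metrics [Ba1, Corollary 1.1]. Theorem 1.1 gives an unconditional identification, with the shift described through the Abel map rather than through holonomy. To our knowledge, part (a) and the threshold in (b) and (c) are new even for a disc. We use no result of [BLR1, BLR2, Ba1]. We also do not recover the joint convergence with the Temperleyan forest proved in [BLR1].

Several ingredients are borrowed. Determinantal formulas for height correlations come from [Ke], the sign rule is a case of [CR], and families of twisted Kasteleyn operators are used in [Du, Ba1]. The analysis of the limiting correlations through their poles and through theta functions follows [CLR, BN, Ni, CD, Ba2]. That planarity can replace microscopic regularity was shown for loop-erased walk by Yadin and Yehudayoff [YY]. Lemma 3.2 adapts the $K_{3,3}$ argument from the proof of Tutte's embedding theorem [Tu], and Lemma 6.5 is the martingale argument of [CEP].

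### 1.3 Overview of the proof and organisation of the paper

In this generality the entries of the inverse Kasteleyn matrix need have no asymptotics. We study instead the operator that takes a harmonic function near a path to the harmonic form with the corresponding jump across the path.

- Section 2 contains the setup.
- Section 3 relates the Kasteleyn matrix to harmonic forms. A planarity argument identifies their behaviour at monomers.
- Section 4 proves that the jump operators and their traces converge. The main point is a bound at the ends of the path, obtained by moving the jump onto a level line of the harmonic function.
- Section 5 deduces (a), removing the Kasteleyn signs by analytic continuation.
- Section 6 proves (b) by a recursion over scales, and Appendix A proves (c).

## 2. Background and setup

### 2.1 Discretisation setup

Let $M$ be compact and connected, with a fixed finite atlas. A **ball** is a Euclidean disc in a chart, or a half-disc centred on $\partial M$. We write $LB$ for the concentric dilate of $B$ by a factor $L$.

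For each $\delta$ take a finite cell decomposition of $M$ with $\partial M$ as a subcomplex, such that the largest diameter of a cell tends to $0$. Let $\Gamma$ be the graph of edges not contained in $\partial M$. Oriented edges carry weights $w(x,y)>0$. (Zero weights can be replaced by sufficiently small positive ones.) The **walk** jumps at these rates and stops on $\partial M$. Its generator is
$$\Delta U(x)=\sum_y w(x,y)\,(U(y)-U(x)).$$

The black vertices of the superposition $\hat G$ are the interior vertices and the faces. The white vertices are the edges of $\Gamma$. An edge $e=xy$ is joined to an interior endpoint $x$ with weight $w(x,y)$, and to each adjacent face with weight $1$. Every **corner** $(v,f)$ of a face $f$ at an interior vertex $v$ gives a quadrangle of $\hat G$.

We obtain $G=G^\delta$ by removing a fixed number of vertices of fixed colours, which converge to distinct interior points $p_i$. We assume that $G$ has a dimer cover. By Euler's formula, the number of white monomers minus the number of black ones is then $-\chi(M)$. Put $M^\circ=M\setminus(\partial M\cup\{p_i\})$.

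**(i) Invariance principle.** Let $B$ be a ball and let $x^\delta$ be vertices converging to an interior point $x$ of $B$. The walk from $x^\delta$, stopped on leaving $B$ or hitting $\partial M$, converges in law to Brownian motion from $x$ stopped likewise, as a curve modulo reparametrisation.

We assume (i) throughout. The next assumption is needed only for Section 6.

**(ii) Mesoscopic crossing with exponent $\beta$.** There are $\rho=\rho_\delta\to0$ such that on each compact subset of $M^\circ$, for some $C$ and all small $\delta$:

- cells have diameter at most $C\rho$;
- if $C\rho\le r\le1/C$ and $|z-x|\le2r$, the walk from $x$ hits $B(z,r)$ before leaving $B(x,10r)$ with probability at least $1/C$;
- points at distance at most $\rho$ are joined by a path of diameter at most $C\rho$ which crosses at most $C\rho^{-2\beta}$ edges of $\hat G$.

For simple graphs, the hypotheses of [BLR1, §2.4] give (i) and (ii) with $\rho=\delta$ and $\beta=0$. See the remark on starting points there and the Beurling estimate in [BLR1, §5].

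All limits are taken as $\delta\to0$. Points, paths and parameters may depend on $\delta$ provided they converge, so our statements are locally uniform in them.

### 2.2 Height function and forms

For a path $\gamma$, let $\alpha_\gamma(b,e)$ be its intersection number with the edge of $\hat G$ oriented from the black vertex $b$ to the white vertex $e$. We perturb $\gamma$ slightly if needed. The height increment $h(\gamma)$ is the sum of $\alpha_\gamma$ over the dimers. Replacing $\gamma$ by a path homologous to it in $(M,\partial M)$ changes $h(\gamma)$ by a deterministic constant. Write $\bar h=h-\mathbb Eh$.

Fix paths $\lambda_1,\dots,\lambda_N$ forming a basis of $H_1(M,\partial M;\mathbb Z)$. Let $\mathfrak h_1,\dots,\mathfrak h_N$ be the dual basis of real harmonic forms vanishing along $\partial M$, and put $\mathcal E_{jk}=\int_M\mathfrak h_j\wedge*\mathfrak h_k$. The instanton component is $\mathbf n^\delta=(h(\lambda_j))_j\in\mathbb Z^N$. The scalar component is the function $X^\delta$ on $M$, defined up to a constant by
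$$X^\delta(z)-X^\delta(z')=\bar h(\gamma)-\sum_j\bar h(\lambda_j)\int_\gamma\mathfrak h_j, \tag{2.1}$$
where $\gamma$ is any path from $z'$ to $z$.

Let $\phi$ be the Gaussian free field on $M$, with zero boundary values if $\partial M\neq\emptyset$ and modulo constants otherwise. Its covariance is normalised by $\mathcal G(z,z')\sim-\frac1{2\pi^2}\log|z-z'|$.

### 2.3 Harmonic functions

**Lemma 2.1.** *There is $C$ such that, for every ball $B$ and all small $\delta$, some vertex $x_B\in\frac74B$ satisfies $\sup_BU\le CU(x_B)$ for all $U\ge0$ harmonic in $2B$ and vanishing on $\partial M$. If $B$ is a disc, any vertex of $B$ will do, and $\operatorname{osc}_BU\le(1-1/C)\operatorname{osc}_{2B}U$ for all $U$ harmonic in $2B$.*

*Locally bounded sequences of harmonic functions vanishing on $\partial M$ have subsequences converging locally uniformly, up to $\partial M$, to harmonic functions vanishing on $\partial M$.*

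*Under (ii), the estimates for discs hold for all radii $r\ge C\rho$, uniformly on compact subsets of $M^\circ$. The ratio $2$ may be replaced by any ratio larger than $1$.*

*Proof.* Under either hypothesis, the walk follows a prescribed tube at the scale of $B$ with probability at least $c$, independently of that scale. If $y\in B$ and $U(y)>0$, the maximum principle gives a path from $y$ leaving $2B$ on which $U\ge U(y)$.

In a disc, the walk hits this path whenever it makes a loop around $B$ in $2B$. In a half-disc, put $x_B$ at the top of $\frac32B$ and consider the two tubes following the semicircle from $x_B$ to $\partial M$. Any two trajectories following these respective tubes form a crosscut, which meets the path. So for one of the tubes, every trajectory following it meets the path. In both cases optional stopping gives $U(x_B)\ge cU(y)$.

Decay of oscillation and interior equicontinuity follow. For equicontinuity at $\partial M$, apply the inequality in a small half-disc to the probability of leaving a fixed half-disc before hitting $\partial M$. Limits have the mean value property by (i). ∎

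## 3. The Kasteleyn matrix and harmonic forms

### 3.1 Signs and twists

A **form** is an antisymmetric function $\omega$ on the oriented edges of $\Gamma$, set to zero on removed edges and on $\partial M$. At the black vertices of $G$ define
$$K\omega(x)=\sum_yw(x,y)\,\omega(x,y),\qquad K\omega(f)=\sum_{e\in\partial f}\omega(e).$$
Once the edges of $\Gamma$ are oriented, $K$ is a signed weighted adjacency matrix of $G$. The product of the signs around each quadrangle of $\hat G$ is $-1$.

Twist $K$ by a $\pm1$ local system with monodromy $-1$ around every monomer. Such a system exists, since the number of monomers is even when $M$ is closed. We take it independent of $\delta$ away from the $p_i$. For $t\in\mathbb C^N$, multiply each edge weight further by $\exp(2\pi i\sum_jt_j\alpha_{\lambda_j})$. The resulting matrix $K_t$ acts on forms with values in a flat line bundle. From now on $K$ means $K_t$.

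**Lemma 3.1.** *There are signs $\epsilon(n)$, $n\in\mathbb Z^N$, such that*
$$\det K_t=\sum_{\mathbf m}\epsilon(\mathbf n^\delta(\mathbf m))\,\mathrm{weight}(\mathbf m)\,e^{2\pi i\,t\cdot\mathbf n^\delta(\mathbf m)}.$$

*Proof.* If two covers have the same $\mathbf n^\delta$, their difference is null-homologous, by Lefschetz duality. Its cycles $C_1,\dots,C_l$ therefore bound, modulo $2$, a subsurface $S$. Say that $S$ has $F$ quadrangles, $E$ interior edges and $V$ interior vertices.

The relative sign of the two terms is the product of $\prod_i(-1)^{|C_i|/2+1}$, of $(-1)^F$, and of the monodromy along $\partial S$. We have $4F=2E+\sum|C_i|$ and $V-E+F\equiv l \pmod 2$. So the first two factors give $(-1)^V$. The interior vertices other than monomers are matched among themselves, so the third factor is also $(-1)^V$. ∎

When $\det K_t\ne0$, dividing these terms by their sum defines a complex measure. We denote its expectation by $\mathbb E_t$ and its cumulants by $\kappa_t$.

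### 3.2 Behaviour at the monomers

A form is **harmonic** on a set if $K\omega=0$ at the black vertices there. Away from monomers, this means that locally $\omega=dU$ with $\Delta U=0$ and $U=0$ on $\partial M$.

Near a monomer we pass to the double cover branched there. The lifted form is odd and closed, so it has an odd primitive $U$.

- At a removed face, $U$ is harmonic everywhere.
- At a removed vertex, $U$ vanishes at that vertex and is harmonic elsewhere.
- At a removed edge, its four lifted halves meet at a new vertex $o$. Then $U$ vanishes at $o$ and its four neighbours, and is harmonic everywhere.

In all cases $|U|$ obeys the maximum principle. Boundedness and convergence of harmonic forms refer to these local primitives. We write $\|\omega\|_B$ for the oscillation of $U$ on a ball $B$. For an annulus, we take the largest oscillation over its half-annuli.

Call a continuum harmonic form with values in the flat bundle **admissible** if it vanishes along $\partial M$ and its odd primitive is $O(|z-p_i|^{1/2})$ at black points and $O(|z-p_i|^{3/2})$ at white points.

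**Lemma 3.2.** *A locally bounded sequence of harmonic forms on an open subset of $M$ has a subsequence converging locally uniformly to an admissible form.*

*Proof.* Use Lemma 2.1 away from the monomers. Near $p_i$ the limiting primitive is bounded, odd and harmonic in $\zeta=(z-p_i)^{1/2}$. It therefore extends harmonically by $0$ at $\zeta=0$, and the convergence is uniform by the maximum principle.

It remains to show that its gradient vanishes at $0$ when the monomer is white. Suppose not. After taking a real or imaginary part, rescaling and changing coordinate, we may assume $U\to\operatorname{Im}\zeta$ uniformly on the unit disc. Extend $U$ linearly along edges.

*Step 1: disjoint paths.* Let $e=xy$ be the removed edge, and fix a dimer cover. From each vertex of $\Gamma$, move along the edge to which it is matched. The paths obtained from $x$ and $y$ can neither close a loop nor meet inside a small disc about $p_i$. Otherwise there would be a simple cycle each of whose edges is $e$ or is matched to a vertex of the cycle. The black vertices strictly inside it would have to be matched to white vertices strictly inside, and these are fewer by Euler's formula. Lifting, we get four paths from $o$ leaving the unit disc, disjoint except at $o$.

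*Step 2: the two signs touch.* Let $B$ be either of the discs $B(\pm\frac12,\frac14)$. Call a component of $\{U\neq0\}$ in $B$ *large* if $|U|>1/100$ somewhere on it. We claim that, for small $\delta$, some point lies in the closures of both a large positive and a large negative component.

Suppose not. Let $V=U$ on the large positive and the small negative components, and $V=0$ elsewhere. Near a zero of $U$ touching no large negative component, $V\le U$. Near a zero touching no large positive component, $V\le0$. In each case there is equality at the zero. Near every other point, $V=U$ or $V=0$.

Hence $V$ is concave along edges, and the weighted sum of its outgoing slopes at each vertex is nonpositive. So $\Delta V\le0$. But $|V-U^+|\le1/100$, while $(\operatorname{Im}\zeta)^+$ vanishes at the centre of $B$ and has mean $1/(5\pi)$ on the concentric circle of radius $1/5$. This contradicts (i).

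*Step 3: planarity.* Join the two points given by Step 2 through their positive components and $\{\operatorname{Im}\zeta>1/400\}$. Do the same on the negative side, and erase loops. This gives a Jordan curve around $o$ consisting of a positive arc, a negative arc and two zeros. Let $J$ be the closed region it bounds.

By the maximum principle, each component of $\{U>0\}\cap J$ meets the positive arc. So this set is connected, and so is $\{U<0\}\cap J$. Follow three of the paths of Step 1 up to the first point near which $U$ is not identically zero. These three points are distinct zeros in $J\setminus\{o\}$. Each touches both sets, either by harmonicity or because it lies on the curve. Each is also joined to $o$ by its own path of zeros. We have found a planar $K_{3,3}$ minor, which is impossible. ∎

### 3.3 The double of the surface

Let $\Sigma$ be the union of $M$ and its mirror image, glued along $\partial M$. It has two components if $M$ is closed. Let $\sigma$ be the reflection and put $\hat\gamma=\gamma-\sigma\gamma$. For a harmonic form $\omega$ vanishing along $\partial M$, put $\hat\omega=\omega^{1,0}$ on $M$ and $\hat\omega=-\sigma^*\omega^{0,1}$ on the mirror image. Then $\hat\omega$ is holomorphic and $\int_{\hat\gamma}\hat\omega=\int_\gamma\omega$.

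Admissible forms correspond in this way to holomorphic sections of a line bundle $\mathcal L_t$ on $\Sigma$. It is generated by $z^{1/2}dz$ at white points and by $z^{-1/2}dz$ at black points. By the balance of monomers, its degree on each component is half that of the canonical bundle.

The cycles $\hat\lambda_j$ have zero mutual intersections, and by Lefschetz duality they are the $A$-cycles of a symplectic basis. The normalised differentials are the $\hat{\mathfrak h}_j$. The bilinear relations give $\operatorname{Im}\tau=\mathcal E/2$ for the period matrix $\tau$. The twist by $t$ has monodromy $1$ on the $A$-cycles and $e^{\pm2\pi it_j}$ on the $B$-cycles, so it translates $\mathcal L_0$ by $\pm t$ in the Jacobian. Put $\theta(t)=\sum_{n\in\mathbb Z^N}e^{i\pi n\cdot\tau n+2\pi in\cdot t}$. We need two classical facts.

**Riemann's theorem** [Fay, Chapter I]. There is $\mathbf c\in\mathbb C^N$ such that $\mathcal L_t$ has no nonzero holomorphic section exactly when $t$ lies in
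$$\Omega=\{t:\theta(t+\mathbf c)\neq0\}.$$
Up to sign, $\mathbf c$ is the Abel image of $\mathcal L_0$ shifted by the Riemann constants.

**Fay's identity** [Fay, Corollary 2.12]. For $t\in\Omega$, let $S_t(z,z')$ be the Szegő kernel of $\mathcal L_t$, whose only singularity is a pole $1/(z-z')$ on the diagonal. Then
$$-S_t(z,z')S_t(z',z)=\mathcal B(z,z')+\sum_{j,k}\partial_j\partial_k\log\theta(t+\mathbf c)\,\hat{\mathfrak h}_j(z)\hat{\mathfrak h}_k(z'), \tag{3.1}$$
where $\mathcal B$ does not depend on $t$.

If $\Sigma$ is disconnected, apply both facts to each component. By the modular transformation law, the product of the two theta functions equals $\theta$ up to an affine change of variable and the exponential of a quadratic polynomial. This affects only $\mathbf c$ and $\mathcal B$.

### 3.4 From local to global solutions

**Proposition 3.3.** *Let $t\in\Omega$. Then $K$ is invertible for small $\delta$. Let $(O_a)$ be a finite open cover of $M$, and suppose $K\eta_a=g$ on $O_a$. If the differences $\eta_a-\eta_b$ are locally bounded on the overlaps, then $K^{-1}g-\eta_a$ is locally bounded on $O_a$. If the differences converge, so does $K^{-1}g-\eta_a$.*

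*Proof.* Choose finitely many closed balls $D_i\subset O_{a(i)}$ whose interiors cover $M$, each centred at the monomer it contains, if any. Given $K\omega=g$, let $\Lambda=\max_i\|\omega-\eta_{a(i)}\|_{D_i}$. Each $\omega-\eta_a$ is locally $O(\Lambda+1)$ on $O_a$.

If $\Lambda\to\infty$, Lemma 3.2 gives subsequential limits of $(\omega-\eta_a)/\Lambda$. They agree on the overlaps and define a nonzero admissible form on $M$, which is impossible for $t\in\Omega$. The same argument, applied to a normalised element of $\ker K$, proves invertibility. Finally, two subsequential limits of the family $(\omega-\eta_a)_a$ differ by a global admissible form, so they coincide. ∎

## 4. Height increments and jump operators

Let $K^\gamma$ be obtained from $K$ by multiplying each edge weight by $\alpha_\gamma$, and put $T_\gamma=K^{-1}K^\gamma$. Multiplying the weights by $\exp(\sum s_i\alpha_{\gamma_i})$ multiplies $\det K$ by $\mathbb E_t\exp(\sum s_ih(\gamma_i))$. Differentiating the logarithm gives, for disjoint paths and small $\delta$,
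$$\kappa_t(h(\gamma_1),\dots,h(\gamma_m))=(-1)^{m-1}\sum_{\text{cyclic orders}}\operatorname{Tr}\,(T_{\gamma_{i_m}}\cdots T_{\gamma_{i_1}}). \tag{4.1}$$

To compute $T_\gamma du$ for $u$ harmonic near $\gamma$, we need local solutions of $K\eta=K^\gamma du$. Near a point of a segment $\gamma$ other than an interior endpoint, $\alpha_\gamma(b,e)=\psi(e)-\psi(b)$, where $\psi$ is the indicator of one side. There $\psi\,du$ is a solution. Only the interior endpoints require work.

### 4.1 The endpoint estimate

Let $\ell$ be a ray starting at a point $z$ in the quadrangle $(v,f)$. Write $\alpha=\alpha_\ell$, and let $I(x,y)=\alpha(x,e)-\alpha(y,e)$ be the intersection number of $\ell$ with the edge $e=xy$. Let $u$ be harmonic with $u(v)=0$, and suppose that
$$\Delta W(x)=-\sum_yw(x,y)I(x,y)u(y). \tag{4.2}$$
We claim that
$$\eta_\ell(x,y)=-dW(x,y)+\alpha(y,e)u(y)-\alpha(x,e)u(x)$$
solves $K\eta_\ell=K^\ell du$.

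To see this, apply the matrix with weights $Ke^{s\alpha}$ to the form $e^{-s\alpha(y,e)}U(y)-e^{-s\alpha(x,e)}U(x)$. At a vertex $x$ the result is $\sum_yw(x,y)(e^{sI(x,y)}U(y)-U(x))$. At a face the terms cancel corner by corner, except at $(v,f)$, which contributes $O(s)U(v)$. For $U=u+sW$ everything is $O(s^2)$, and the coefficient of $s$ gives the claim.

Near points of $\ell$ other than $z$, we have
$$\eta_\ell=\psi\,du-d(W+\psi u), \tag{4.3}$$
and $W+\psi u$ is harmonic.

**Lemma 4.1.** *Let $u$ be harmonic in a disc $B(z,4r)$, with $u(v)=0$ and $|u|\le1$. For $\varepsilon>0$ and small $\delta$, equation (4.2) has a solution on $B(z,2r)$ with $|W(x)|\le C_\varepsilon$ for $\varepsilon r\le|x-z|\le2r$. The constant does not depend on $r$. Under (ii) this holds for all $r\ge C_\varepsilon\rho$.*

*Proof.* We may assume $u$ is real. Call an edge $xy$ *nodal* if $u(x)u(y)\le0$. There is a simple curve $\ell_0$ from $z$ to $\partial B(z,3r)$ which crosses only nodal edges, each at most once. Otherwise $f$ would be surrounded by a cycle on which $u$ has a constant strict sign, contradicting $u(v)=0$.

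Let $I_0$ denote intersection numbers with $\ell_0$. Since $\Delta u=0$,
$$\Delta|u|(x)=\sum_yw(x,y)\big(|u(y)|-\operatorname{sgn}(u(x))u(y)\big)\ge\sum_{xy\text{ nodal}}w(x,y)|u(y)|.$$
Let $W_0$ solve (4.2), with $I_0$ in place of $I$, in $B(z,\frac52r)$ with zero boundary values. Then $|\Delta W_0|\le\Delta|u|$, so $|W_0|\le1$ by the maximum principle.

It remains to move the cut back to $\ell$. Let $\operatorname{Arg}$ and $\operatorname{Arg}_0$ be branches of $\arg(\cdot-z)$ on $B(z,3r)$ cut along $\ell$ and $\ell_0$ respectively, both bounded by $4\pi$ on the outer circle. Then $I-I_0=d\varphi$, where $\varphi=\pm(\operatorname{Arg}_0-\operatorname{Arg})/2\pi$. So $W=W_0-\varphi u$ solves (4.2). It suffices to prove
$$|u(x)|\le Ce^{-c|\varphi(x)|}\qquad\text{for }\varepsilon r\le|x-z|\le2r. \tag{4.4}$$

Let $E$ be the event that the walk from $x$ reaches $\partial B(z,3r)$ without crossing $\ell_0$. Stopping the walk when $u$ vanishes or changes sign gives $|u(x)|\le\mathbb P_x(E)$.

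Divide the walk into rounds. A round lasts until the argument has changed by $2\pi$ or the walk enters $B(z,\varepsilon r/2)$. If the walk is then in $B(z,\varepsilon r)$, the round is prolonged until it leaves that disc. In each round the walk reaches the outer circle along a radial tube with probability at least $c_\varepsilon$. So the number of rounds has a geometric tail.

On $E$, an excursion inside $B(z,\varepsilon r)$ changes $\operatorname{Arg}_0$ by at most $2\pi$. Indeed, it contains a simple crosscut of that disc with the same endpoints, and such a crosscut winds at most $2\pi$ about the centre. Hence each round changes $\operatorname{Arg}_0$ by at most $5\pi$. So $E$ requires at least $c|\varphi(x)|-C$ rounds, which proves (4.4). ∎

**Lemma 4.2.** *Let $t\in\Omega$, and let $\gamma$ be a segment in $M^\circ$, except that one endpoint may lie on $\partial M$. Let $u^\delta\to u$ be harmonic in a ball containing $\gamma$ and no $p_i$, and vanish on $\partial M$. Then $T_\gamma du^\delta$ converges locally uniformly off $\gamma$ to the form whose double is*
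$$\pm\frac1{2\pi i}\int_{\hat\gamma}S_t(\cdot,\zeta)\,\widehat{du}(\zeta).$$
*The sign depends only on orientation conventions.*

*Proof.* We may assume $u^\delta$ is real. Near an interior endpoint $z$, subtract $u^\delta(v)$ and use Lemma 4.1. By (4.3) and Lemma 2.1, along a subsequence $W$ converges away from $z$ to a harmonic function with jump $\pm(u-u(z))$ across the ray.

Write $u=\operatorname{Re}F$ with $F$ holomorphic. The function
$$W_*=\pm\tfrac1{2\pi}\operatorname{Im}\big[(F-F(z))\log(\cdot-z)\big]$$
has the same jump, so $\lim W-W_*$ is harmonic in a punctured disc. We show that its singularity is removable.

Apply Lemma 4.1 with a small radius $r'$ and $\varepsilon=1/2$. This gives another solution $W'$, which is $O(r')$ on the annulus at scale $r'$. The difference $W-W'$ is discrete harmonic in the whole of $B(z,2r')$, so its limit is regular at $z$. Thus $\lim W-W_*$ has the same logarithmic and polar coefficients as $\lim W'-W_*$. The latter function is $O(r'|\log r'|)$ on that annulus. Letting $r'\to0$ shows that these coefficients vanish. In particular the gradient of $\lim W$ grows at most logarithmically at $z$.

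Now apply Proposition 3.3 with the local solutions $0$, $\psi\,du^\delta$ and $\pm\eta_\ell$. The double of any subsequential limit is holomorphic off $\hat\gamma$, jumps by $\widehat{du}$ across $\hat\gamma$, and has at most logarithmic singularities at its ends. The Cauchy integral has the same properties. Their difference is a global section of $\mathcal L_t$, hence zero. ∎

### 4.2 Convergence of traces

**Proposition 4.3.** *Let $t\in\Omega$ and $m\ge2$. For disjoint polygonal paths avoiding the $p_i$ and meeting $\partial M$ only at their ends,*
$$\operatorname{Tr}(T_{\gamma_m}\cdots T_{\gamma_1})\to(\pm2\pi i)^{-m}\int_{\hat\gamma_1}\!\!\cdots\!\int_{\hat\gamma_m}S_t(z_1,z_m)S_t(z_m,z_{m-1})\cdots S_t(z_2,z_1).$$

*Proof.* By subdivision, assume that each $\gamma_i$ is a segment in $\frac12B_i$, where the balls $100B_i$ are disjoint and contain no monomer. For $u$ harmonic in $30B_1$ and vanishing on $\partial M$, let $A^\delta u$ be the primitive of $T_{\gamma_m}\cdots T_{\gamma_1}du$ on $70B_1$. Normalise it to vanish on $\partial M$, or at a vertex nearest the centre if $B_1$ is a disc. By Lemmas 2.1 and 4.2, $A^\delta$ is uniformly bounded in supremum norm. Moreover $A^\delta u^\delta\to Au$ whenever $u^\delta\to u$, where $A$ is the iterated Cauchy integral.

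Let $H(x,y)$ be the probability that the walk from $x$ leaves $60B_1$ at $y\notin\partial M$. The primitive of any form in the range of $T_{\gamma_m}$ can be expanded in the functions $H(\cdot,y)$, the coefficients being its values at $y$. Cyclicity of the trace therefore gives
$$\operatorname{Tr}(T_{\gamma_m}\cdots T_{\gamma_1})=\sum_y\big(A^\delta H(\cdot,y)\big)(y)=\sum_y\nu^\delta(y)\,(A^\delta P_y)(y). \tag{4.5}$$
Here $\nu^\delta=H(x_{30B_1},\cdot)$ and $P_y=H(\cdot,y)/\nu^\delta(y)$. By Lemma 2.1, $0\le P_y\le C$ on $30B_1$, and terms with $\nu^\delta(y)=0$ vanish.

By the same lemma, the joint laws of $(P_y,y)$ under $\nu^\delta$ are tight. Let $(P,Y)$ be a subsequential limit. The sum (4.5) converges along the subsequence to the integral of $(AP)(Y)$.

For continuous $g$, the sum $\sum_y\nu^\delta(y)P_y(x)g(y)$ converges by (i) to the harmonic extension of $g$ at $x$. So the conditional mean of $P$ given $Y$ is the continuum Poisson kernel at $Y$, relative to $\lim\nu^\delta$. Since $A$ is linear, we may replace $P$ by this kernel. Poisson's formula then identifies the output variable of $A$ with its integration variable on $\hat\gamma_1$, which gives the stated integral. ∎

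## 5. Convergence of correlations

### 5.1 Precise statement of the result

Put $s=2\mathcal E^{-1}\operatorname{Im}\mathbf c$. Let $\mathbf n\in\mathbb Z^N$ be independent of $\phi$, with
$$\mathbb P(\mathbf n=n)\propto\exp\Big(-\frac\pi2\,(n+s)\cdot\mathcal E(n+s)\Big). \tag{5.1}$$
Another choice of the $\pm1$ local system changes $\mathbf c$ by a real vector, modulo periods. So, given the basis $(\lambda_j)$, the class of $s$ modulo $\mathbb Z^N$ depends only on the conformal type of $M$ with its coloured points.

**Theorem 5.1.** *Assume (i). There are deterministic $n_\delta\in\mathbb Z^N$ such that, for every $\Phi:\mathbb Z^N\to\mathbb C$ of at most exponential growth and every $m\ge0$,*
$$\mathbb E\Big[\Phi(\mathbf n^\delta-n_\delta)\prod_{i=1}^m\big(X^\delta(z_i)-X^\delta(z_i')\big)\Big]\to\mathbb E\Phi(\mathbf n)\;\mathbb E\prod_{i=1}^m\big(\phi(z_i)-\phi(z_i')\big),$$
*locally uniformly over distinct points $z_1,z_1',\dots,z_m,z_m'\in M^\circ$. The last expectation is defined by Wick's formula.*

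### 5.2 Proof of Theorem 5.1

*Step 1: cumulants.* Let $t\in\Omega$ and combine (4.1) with Proposition 4.3. For $m\ge3$ the resulting integrand is holomorphic on $\Sigma^m$. Indeed, the residues at $z_i=z_j$ cancel between the cyclic orders in which $i$ and $j$ are adjacent and exchanged.

For $m=2$ the integrand is symmetric, and its only singularity is $-\frac1{4\pi^2}(z_1-z_2)^{-2}$. The double of $d_{z_1}d_{z_2}\mathcal G$ has the same singularity. Since the $\hat{\mathfrak h}_j$ span the holomorphic differentials, we get for $m\ge2$
$$\kappa_t(h(\gamma_1),\dots,h(\gamma_m))\to\mathbf 1_{m=2}\,\mathcal G(\gamma_1,\gamma_2)+\sum_{j_1,\dots,j_m}a_{j_1\dots j_m}(t)\prod_i\int_{\gamma_i}\mathfrak h_{j_i}. \tag{5.2}$$
Here $\mathcal G(\gamma_1,\gamma_2)$ is the covariance of the increments of $\phi$ along the two paths. By (3.1), $(2\pi i)^2a_{jk}(t)-\partial_j\partial_k\log\theta(t+\mathbf c)$ is constant.

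Formula (5.2) extends to paths which cross, provided their endpoints are distinct. Both sides are additive and homotopy invariant in each path. Cut the paths at generic points into short pieces. In each $m$-tuple of pieces, those which meet lie in small balls, where they can be replaced by disjoint arcs with the same endpoints. In particular any of the $\gamma_i$ may be copies of the $\lambda_j$, for which the $\mathcal G$ term vanishes.

*Step 2: the determinant.* We have $\partial_j\partial_k\log\det K_t=(2\pi i)^2\kappa_t(\mathbf n_j^\delta,\mathbf n_k^\delta)$, and $\Omega$ is connected. By Step 1 there are a symmetric matrix $R$ and constants $a_\delta,b_\delta$ such that
$$e^{a_\delta-2\pi i\,b_\delta\cdot t}\det K_t\to e^{t\cdot Rt}\,\theta(t+\mathbf c)$$
locally uniformly on $\Omega$. Both $\det K_t$ and $\theta$ are $\mathbb Z^N$-periodic. So $e^{-2\pi ib_\delta\cdot k}\to e^{2k\cdot Rt+k\cdot Rk}$ for all $k\in\mathbb Z^N$ and $t\in\Omega$. This forces $R=0$ and $b_\delta=n_\delta+o(1)$ with $n_\delta\in\mathbb Z^N$.

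Let $E_n$ be the event $\{\mathbf n^\delta-n_\delta=n\}$. By Lemma 3.1 there are constants $c_\delta$ with
$$F_\delta(t):=c_\delta\sum_n\epsilon(n+n_\delta)\,\mathbb P(E_n)\,e^{2\pi i\,t\cdot n}\to\theta(t+\mathbf c)\quad\text{on }\Omega.$$

*Step 3: removing the signs.* Every point of $\mathbb C^N$ is the centre of a complex disc whose boundary lies in $\Omega$, and this persists under small translations. By the maximum principle, locally uniform bounds and convergence of entire functions therefore extend from $\Omega$ to $\mathbb C^N$.

Hence the Fourier coefficients of $F_\delta$ converge to those of $\theta(\cdot+\mathbf c)$, and they are $O(e^{-A|n|})$ for every $A$, uniformly in small $\delta$. Taking absolute values removes the signs. As $\operatorname{Im}\tau=\mathcal E/2$, we obtain $\mathbb P(E_n)\to\mathbb P(\mathbf n=n)$, and $|c_\delta|$ has a finite positive limit.

For any functions $V^\delta$ of the dimer cover, $F_\delta(t)\,\mathbb E_tV^\delta$ is entire, with Fourier coefficients $\pm c_\delta\,\mathbb E[V^\delta;E_n]$. The same argument gives the following.

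> **(T)** If $\mathbb E_tV^\delta$ is locally uniformly bounded on $\Omega$, then $\sum_ne^{A|n|}\,|\mathbb E[V^\delta;E_n]|$ is bounded for every $A$. If $\mathbb E_tV^\delta\to0$ locally uniformly on $\Omega$, this sum tends to $0$.

*Step 4: the scalar component.* Fix $t_0\in\Omega$. Let $Y(\gamma)$ be $h(\gamma)-\sum_j\mathbf n_j^\delta\int_\gamma\mathfrak h_j$ minus its $\mathbb E_{t_0}$-mean. By (5.2) and multilinearity, the joint cumulants of order at least two of the $Y(\gamma_i)$ converge to those of the increments of $\phi$. Also
$$\partial_j\mathbb E_tY(\gamma)=2\pi i\,\kappa_t(Y(\gamma),\mathbf n^\delta_j)\to0,$$
so $\mathbb E_tY(\gamma)\to0$ on $\Omega$.

Hence $\mathbb E_t\prod_iY(\gamma_i)$ converges to the Wick sum. Apply (T) to the product minus this sum. The case $m=1$ gives $\mathbb EY(\gamma)\to0$, so $Y(\gamma)$ differs from the increment (2.1) by a deterministic $o(1)$. The theorem follows. ∎

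## 6. Convergence of the height function

### 6.1 Precise statement of the result

**Theorem 6.1.** *Assume (i) and (ii) with $0\le\beta<1$. For every $a>\beta$, the pair $(X^\delta,\mathbf n^\delta-n_\delta)$ converges in law to $(\phi,\mathbf n)$, with the first coordinate in $H^{-a}_{\rm loc}(M^\circ)$ modulo constants. If $\beta<1/2$, all joint moments of $\mathbf n^\delta-n_\delta$ and $\int fX^\delta$ converge as well, for $f\in C_c^\infty(M^\circ)$ of mean zero.*

By (2.1), the centred height on the universal cover of $M^\circ$ then converges in law to
$$\phi+\sum_j(\mathbf n_j-\mathbb E\mathbf n_j)\int\mathfrak h_j.$$

### 6.2 Estimates at a single scale

In this subsection we assume (ii). Constants are uniform for centres in a compact subset of $M^\circ$ and for $t$ in a compact subset of $\Omega$. Write $\mathsf l(r)=1+|\log r|$.

**Lemma 6.2.** *Fix $L\ge3$ and let $B=B(x,r)$ with $r\ge C_L\rho$. Suppose that $K\eta=0$ on $4B\setminus B$ and $\|\eta\|_{3B\setminus2B}\le1$. Put $\mathcal S_r\eta=K^{-1}(\mathbf 1_BK\eta)$. Then*
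$$\|\mathcal S_r\eta-\eta\|_{3B}+\|\mathcal S_r\eta\|_{LB\setminus3B}\le C_L\,\mathsf l(r).$$
*The factor $\mathsf l(r)$ can be omitted if $\eta$ has zero period around the annulus.*

*Proof.* For $r$ bounded below this follows from Proposition 3.3. So assume that $10LB$ lies in a concentric disc $D$ of fixed radius.

*Zero period.* Write $\eta=dU_0$ on $4B\setminus2B$ and set $U_0=0$ on $2B$. We may take $|U_0|\le C$ on $3B$. Put $B'=2.2B$ and $g=\mathbf 1_{B'}\Delta U_0$. Since $g$ vanishes on faces, $K^{-1}g=dV$ on $2D$. Within $4B$ the form $\eta-dU_0$ is supported in $B'$. Hence $\mathcal S_r\eta=dV$ on $2D\setminus B'$, and $\mathcal S_r\eta-\eta=d(V-U_0)$ on $3B$. We must bound $\operatorname{osc}_{LB}V$.

Let $q(y)$ be the probability that the walk from $y$ leaves $D$ before hitting $B'$. Let $q_0$ be its minimum on $3B\setminus2.5B$. By Lemma 2.1 and the maximum principle, $q\le C_Lq_0$ on $LB$. Optional stopping gives
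$$\operatorname{osc}_{LB}V\le\operatorname{osc}_{B'}V+C_L\,q_0\operatorname{osc}_{1.5D}V.$$
Since $V-U_0$ is harmonic in $3B$, we also have $\operatorname{osc}_{B'}V\le(1-c)\operatorname{osc}_{3B}V+C$. It therefore suffices to show that $\operatorname{osc}_{1.5D}V\le C/q_0$.

Let $U_1$ solve $\Delta U_1=g$ in $2D$ with zero boundary values. The maximum $\Lambda$ of $|U_1|$ is attained in $B'$. From $3B\setminus2.5B$ the walk leaves $2D$ before hitting $B'$ with probability at least $cq_0$, so $|U_1|\le(1-cq_0)\Lambda$ there. The maximum principle for $U_1-U_0$ gives $\Lambda\le(1-cq_0)\Lambda+C$, that is, $\Lambda\le C/q_0$. Proposition 3.3, with the local solutions $dU_1/\Lambda$ on $2D$ and $0$ outside $\overline D$, now gives $\operatorname{osc}_{1.5D}V\le C\Lambda$.

*Nonzero period.* Let $g_r(y)$ be the expected change of $\arg(\cdot-x)$ along the walk from $y$, until it leaves $20B\setminus\frac12B$. This is bounded, because the walk has probability at least $c$ of leaving before each further turn. The form $\vartheta_r=(d\arg+dg_r)/2\pi$, extended by zero inside, is harmonic on $16B\setminus B$. It is bounded there and has period $1$.

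Subtracting a bounded multiple of $\vartheta_r$ from $\eta$, we are reduced to the case $\eta=\vartheta_r$. Now
$$\mathcal S_r\vartheta_r=\mathcal S_{4r}(\vartheta_r-\vartheta_{4r})+\mathcal S_{4r}\vartheta_{4r},$$
and $\vartheta_r-\vartheta_{4r}$ has zero period. By the first case,
$$\|\mathcal S_r\vartheta_r-\vartheta_r\|_{12B}\le C+\|\mathcal S_{4r}\vartheta_{4r}-\vartheta_{4r}\|_{48B}.$$
Iterating up to a fixed radius bounds the left side by $C\,\mathsf l(r)$. This also bounds $\mathcal S_r\vartheta_r$ on $12B\setminus2B$. Using the displayed identity $O(\log L)$ more times extends the bound to $LB\setminus3B$. ∎

**Proposition 6.3.** *Fix $m$ and $L$. Suppose that $z_1,z_1',\dots,z_m,z_m'$ lie in a disc of radius $Lr$ and are at mutual distances at least $r\ge C_{m,L}\,\rho$. Then*
$$\sum_n\Big|\mathbb E\Big[\prod_{i=1}^m\big(X^\delta(z_i)-X^\delta(z_i')\big);E_n\Big]\Big|\le C_{m,L}\,\mathsf l(r)^m.$$

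*Proof.* For $r$ bounded below, use Section 5. Otherwise, by compactness of the rescaled configurations, the pairs can be joined by polygonal paths of length $O(r)$, with boundedly many sides and at mutual distances at least $cr$. Subdivide these as in Proposition 4.3, using discs $B_i$ of radius comparable to $r$.

A segment $\gamma\subset\frac12B_i$ is the difference of two rays $\ell\supset\ell'$. For $u$ harmonic in $30B_i$, Lemma 4.1 gives a solution $\eta=\eta_\ell-\eta_{\ell'}$ of $K\eta=K^\gamma du$ on $4B_i$. By (4.3), $\|\eta\|_{3B_i\setminus2B_i}\le C\|du\|_{30B_i}$. Lemma 6.2 then yields
$$\|T_\gamma du\|_{70B_j}\le C\,\mathsf l(r)\,\|du\|_{30B_i}\qquad(j\ne i).$$

By (4.5) and (4.1), the cumulants $\kappa_t$ of order $k\ge2$ of the height increments are $O(\mathsf l(r)^k)$. The means $\mathbb E_t\bar h(\gamma)$ are bounded by Section 5, on writing $\gamma$ as a difference of two long paths. So the $\mathbb E_t$-mean of a product of $k$ of these centred increments is $O(\mathsf l(r)^k)$. Apply (T) to each such product divided by $\mathsf l(r)^k$, and use (2.1). ∎

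### 6.3 Two probabilistic lemmas

**Lemma 6.4.** *Let $(Y_i)$ be finitely many real random variables and let $p\ge2$ be an integer. Let $\sim$ be a reflexive symmetric relation under which each index is related to at most $d$ others. Let $S_1,\dots,S_p$ be sums of subfamilies, and put $\varsigma^2=\sum_i\|Y_i\|_p^2$. Let $Z$ be the part of the expansion of $S_1\cdots S_p$ with pairwise unrelated indices. Then*
$$\|S_1\cdots S_p-Z\|_1\le C_{p,d}\,\varsigma^2\big(\varsigma+\max_k\|S_k\|_p\big)^{p-2}.$$
*In particular, if $p$ is even and all the $S_k$ equal $S$, then $\|S\|_p\le C_{p,d}(\varsigma+|\mathbb EZ|^{1/p})$.*

*Proof.* Expand $\prod_{k<l}(1-\mathbf 1_{i_k\sim i_l})$ as a signed sum over graphs on $\{1,\dots,p\}$. The sum over indices factorises over the components of each graph. An isolated vertex $k$ contributes $S_k$. By the arithmetic–geometric mean inequality, a component with $j\ge2$ vertices contributes at most $C\sum|Y_i|^j\le C(\sum Y_i^2)^{j/2}$. Since $\|(\sum Y_i^2)^{1/2}\|_p\le\varsigma$, Hölder's inequality concludes the proof. ∎

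**Lemma 6.5.** *If $\gamma$ crosses $k$ edges, then conditionally on $\mathbf n^\delta$, the increment $h(\gamma)$ is within $C_p\sqrt k$ of its conditional mean in $L^p$.*

*Proof.* Fix a reference cover with the given value of $\mathbf n^\delta$. Covers with this value correspond to integer functions on the faces of $G$, modulo constants, which are constant on $\partial M$ and whose increment across each edge takes one of two prescribed consecutive values. This family of functions is closed under maximum, minimum and integer shifts, and the logarithm of the weight is affine. By Holley's inequality, ordered pinnings on a set of faces give stochastically ordered laws.

Pin the first face of $\gamma$ at $0$ and reveal the heights along $\gamma$ one at a time. At each step the two possible pinnings satisfy $\xi\le\xi'\le\xi+1$. So the conditional mean of the last height changes by at most $1$, and Azuma's inequality applies. ∎

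### 6.4 Proof of Theorem 6.1

By Theorem 5.1 it suffices to prove convergence in law conditionally on each $E_n$. We fix $n$, work under this conditional law, and write $X=X^\delta$. Fix also an even $p$ and $\beta'\in(\beta,1)$.

*Step 1: a recursion over scales.* Let $Q_0\subset M^\circ$ be a closed coordinate square. Write $X_Q$ for the average of $X$ over a dyadic subsquare $Q$. Let $\mu(r)$ be the maximum of $\|X_Q-X_{Q'}\|_p$ over adjacent dyadic squares of side $r$. We claim that
$$\mu(r)\le Cr^{-\beta'}. \tag{6.1}$$

Let $L$ be a large power of $2$. Split $Q$ into $L^2$ squares $q_i$, with translates $q_i'\subset Q'$, and put $Y_i=L^{-2}(X_{q_i}-X_{q_i'})$. Declare $i\sim j$ if $q_i\cup q_i'$ touches $q_j\cup q_j'$. Passing through the dyadic ancestors gives
$$\|X_{q_i}-X_{q_i'}\|_p\le4\sum_{r/L\le r'\le r}\mu(r').$$
For $r\ge C_L\rho$, Lemma 6.4 and Proposition 6.3 therefore give
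$$\mu(r)\le C_L\,\mathsf l(r)+\frac CL\sum_{r/L\le r'\le r}\mu(r'),$$
with $C$ independent of $L$.

For $r\le C_L\rho$, assumption (ii) and Lemma 6.5 give $\mu(r)\le C_L\rho^{-\beta}$. Here the conditional means are bounded by Theorem 5.1 with $m=1$, using a distant third point.

The quantity $\mu_*=\sup_rr^{\beta'}\mu(r)$ is finite for each $\delta$. The two bounds show that $\mu_*\le C_L+CL^{\beta'-1}\mu_*$. Taking $L$ large proves (6.1).

*Step 2: tightness.* Let $D_r$ denote the dyadic martingale difference at scale $r$ on $Q_0$. For $0\le a\le1$, Poincaré's inequality and interpolation give $\|D_rf\|_{L^2}\le Cr^a\|f\|_{H^a}$. For $f$ of mean zero,
$$\int_{Q_0}fX=\sum_r\langle D_rf,D_rX\rangle. \tag{6.2}$$
By (6.1), the $H^{-a}$ norm of $X-X_{Q_0}$ is bounded in $L^p$ for $a>\beta'$. Since $\beta'>\beta$ is arbitrary, compact Sobolev embeddings give tightness for every $a>\beta$.

*Step 3: moments.* A mean-zero test function on $M^\circ$ is a finite sum of mean-zero functions supported in coordinate squares. For these, the tail of (6.2) is small in every $L^p$, uniformly in $\delta$. So it is enough to prove convergence of the joint moments of finitely many differences $X_Q-X_{Q'}$, possibly in different charts.

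Split each of them as in Step 1, into squares of side comparable to $\varepsilon$. Relate two indices if their supports are within distance $\varepsilon$. By (6.1), $\varsigma\le C\varepsilon^{1-\beta'}$. By Lemma 6.4, the joint moment differs from its part with unrelated indices by $O(\varepsilon^{2-2\beta'})$. The same holds for $\phi$. For fixed $\varepsilon$, the part with unrelated indices converges by Theorem 5.1. So all moments converge to the Gaussian ones, which identifies the limit.

*Step 4: unconditional moments.* Suppose $\beta<1/2$, and repeat Steps 1 and 3 without conditioning, with $2\beta<\beta'<1$. In place of Lemma 6.5, use the deterministic bound $|\bar h(\gamma)|\le C_L\rho^{-2\beta}$ together with the moment bounds on $\mathbf n^\delta-n_\delta$. This bounds all moments of $\int fX$, and uniform integrability gives the last assertion. ∎

## Appendix A. Optimality of the exponent

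**Proposition A.1.** *For every $\beta\ge1$ there are discretisations of the square torus, with unit weights, which satisfy (i) and (ii) and have the following property. Let $f\neq0$ be smooth with mean zero. If $\beta=1$, every subsequential limit of $\int fX^\delta$ has strictly larger variance than $\int f\phi$. If $\beta>1$, the sequence $\int fX^\delta$ is not tight.*

*Proof.* Start from the square lattice of mesh $\rho$, and put $k=\lceil\rho^{-2\beta}\rceil$. In each face choose a corner vertex $x_0$ and add vertices $x_1,\dots,x_k$. Join $x_{j-1}$ to $x_j$ by two edges, forming a cycle $C_j$. Draw $C_{j+1}$ inside $C_j$, and let $f_j$ be the face immediately inside $C_j$.

Watched on the original vertices, the walk is simple random walk, and its excursions from them have diameter $O(\rho)$. Points at distance $\rho$ are separated by $O(k)$ edges. So (i) and (ii) hold.

In a dimer cover, $x_k$ and $f_k$ must be matched to the two edges of $C_k$. By downward induction, $x_j$ and $f_j$ are matched to the two edges of $C_j$, in either of two ways. A uniform cover thus consists of a uniform cover of the original graph and $k\rho^{-2}$ independent fair choices.

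Changing one choice shifts the height by $\pm1$ inside the corresponding alternating $4$-cycle. Draw all these $4$-cycles so that they enclose the central square of side $\rho/2$ in their lattice face. Then $\int fX^\delta$ is the corresponding variable for the square lattice, which converges to $\int f\phi$ by Theorem 6.1, plus an independent sum.

The terms of this sum are independent, centred and $O(\rho^2)$, and its variance is of order $k\rho^2\asymp\rho^{2-2\beta}$. The central limit theorem gives both claims. ∎

Drawing the cycles at spacing of order $\delta=\rho/k$ shows that the exponent $1/3$ in Section 1.1 is optimal, since $\beta=1$ corresponds to $\rho\asymp\delta^{1/3}$.
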